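\documentclass[12pt,reqno]{amsart}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}
\usepackage{amssymb,amsthm}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Var}{Var}
\newcommand{\rw}{\mathit{rw}}
\newcommand{\poly}{\mathit{poly}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[Eigenvalue location without a $k$-expression]{Eigenvalue location in graphs of small clique-width without a $k$-expression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the adjacency matrix of a graph with $n$ vertices, $m$ edges and clique-width $k$. We give a randomized algorithm that finds a diagonal matrix congruent to $A-cI$ in time $\Ot(m+\poly(k)\,n)$ from the graph alone. It applies to every real symmetric matrix of rank-width $k$, and it computes a rank decomposition of width $O(k^2)$ on the way. If an expression for the graph is supplied, each value of $c$ takes deterministic time $O(k^{\omega-1}n)$, where $\omega$ is a matrix multiplication exponent.
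\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Many questions in spectral graph theory come down to deciding how many eigenvalues of a graph lie in a given interval. This is known as \emph{eigenvalue location}, and it does not require computing the spectrum. Symmetric matrices $B$ and $B'$ are \emph{congruent} if $B'=P^TBP$ for some nonsingular $P$. By Sylvester's Law of Inertia, the numbers of positive, zero and negative diagonal entries in a diagonal matrix congruent to $A-cI$ are the numbers of eigenvalues of $A$ above, at and below $c$. Linear time algorithms that find such a diagonal matrix were first designed for special classes, such as trees~\cite{JT} and cographs~\cite{JTT}.

Both classes have small \emph{clique-width}. This is the least $k$ for which the graph has a \emph{$k$-expression}, that is, a construction from single vertices with labels in $\{1,\dots,k\}$ by disjoint unions, relabelings, and insertions of all edges between two label classes~\cite{CO}. F\"urer, Hoppen, Jacobs and Trevisan~\cite{FHJT} rewrite a $k$-expression in a form that they call \emph{slick}. They prove that $A-cI$ can be diagonalized in $O(k^3n)$ operations when a slick $k$-expression is given, and they explain how to reach $O(k^2n)$. For matrices given with a tree decomposition of width $k$, the bound $O(k^2n)$ is due to F\"urer, Hoppen and Trevisan~\cite{FHT}, and Solomonik~\cite{Sol} lowered it to $O(k^{\omega-1}n)$. Here $\omega>2$ is any constant such that matrices of order $s$ can be multiplied in $O(s^\omega)$ operations, for instance $\omega=2.372$~\cite{ADW}.

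All these algorithms need a decomposition as part of the input. For tree-width this is a mild requirement, since a tree decomposition of width $O(k^2)$ can be found in time $O(k^7n\log n)$~\cite{FLPSW}. For clique-width it is serious. Expressions are found through the \emph{rank-width} of Oum and Seymour~\cite{OS}, and they may have exponentially many labels. Moreover, all the algorithms known to us that find a rank decomposition of width bounded in terms of $k$ take time at least exponential in $k$; see~\cite{Oum,KS} and the recent papers~\cite{KO,CKO}. The best dependence on $n$ is due to Korhonen and Soko{\l}owski~\cite{KS}. Together with~\cite{FHJT}, it locates eigenvalues in time
\[
f(k)\,n\,2^{\sqrt{\log n}\,\log\log n}+O(m),
\]
where $m$ is the number of edges and $f$ is at least doubly exponential.

The aim of this paper is to remove the requirement while keeping the dependence on $k$ polynomial. Our main result, Theorem~\ref{thr:main}, is a randomized algorithm that receives only the graph and diagonalizes $A-cI$ in time
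\[
\Ot\bigl(m+\poly(k)\,n\bigr),
\]
where $\Ot$ hides a fixed power of $\log n$. It does not need to know $k$, and each further value of $c$ costs $O(k^{2\omega-2}n)$. The theorem holds for every real symmetric matrix of rank-width at most $k$, with no restriction on its entries. We also improve the running time in the original setting: if a slick $k$-expression is given, then each value of $c$ costs $O(k^{\omega-1}n)$, deterministically (Theorem~\ref{thr:given}). As in~\cite{FHJT}, arithmetic operations and comparisons have unit cost.

The main algorithm finds a rank decomposition of width $O(k^2)$, and it rests on two facts. First, if a random diagonal is added to a matrix, then the \emph{inverse} of the sum reveals balanced cuts of rank $O(k^2)$ after few matrix-vector products. Second, a decomposition of a small random principal submatrix allows us to write half of the columns as short combinations of the other half, up to sparse errors. This reduces the inversion to two problems of half the size, so that inverting and decomposing can be done in a single recursion.

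The paper is organized as follows. Section~\ref{sec:rw} contains the facts about rank-width that we use. In Section~\ref{sec:diag} we diagonalize a matrix along a known decomposition, and in Section~\ref{sec:cuts} we obtain a decomposition from an inverse. The full algorithm is in Section~\ref{sec:algorithm}, and its two main steps are illustrated in Section~\ref{sec:example}. Sections~\ref{sec:appl} and~\ref{sec:conclusion} contain applications and open questions.

\section{Rank-Width}
\label{sec:rw}

Let $M$ be a symmetric matrix over a field $\F$, with rows and columns indexed by a set $U$ of \emph{vertices}. We write $M[I,K]$ for the submatrix with rows $I$ and columns $K$, and $M[I]$ for $M[I,I]$. We abbreviate $P\cup\{v\}$ and $P\sm\{v\}$ to $P+v$ and $P-v$. The \emph{cut-rank} of $X\subseteq U$ is
\[
\rho(X)=\rho_M(X)=\rk M[X,U\sm X].
\]
This function is symmetric and submodular~\cite{OS,KR}, that is, $\rho(X)=\rho(U\sm X)$ and $\rho(X\cap Y)+\rho(X\cup Y)\le\rho(X)+\rho(Y)$. Consequently
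\begin{equation}
\label{eq:triangle}
\rho(X\sd Y)\le\rho(X\sm Y)+\rho(Y\sm X)\le\rho(X)+\rho(Y).
\end{equation}
In particular, $|\rho(X)-\rho(Y)|\le|X\sd Y|$.

A \emph{decomposition} of $M$ is a rooted binary tree whose leaves are the elements of $U$. We identify a node with the set of leaves below it. The \emph{width} of the decomposition is the largest cut-rank of a node, and the \emph{rank-width} $\rw(M)$ is the smallest width of a decomposition. It does not depend on the diagonal of $M$, it is not changed by extending the field, and it does not increase when we pass to a principal submatrix.

A \emph{slick $k$-expression}~\cite{FHJT} builds a graph from single labeled vertices with one binary operation. This operation takes a disjoint union, joins label $i$ on the left to label $j$ on the right for all $(i,j)$ in a given relation, and then relabels each side by a given function. Every graph of clique-width at most $k$ has such an expression~\cite[Theorem~1]{FHJT}.

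\begin{remark}
\label{rem:cw}
Vertices with the same label at a node $X$ of the parse tree have the same neighbors outside $X$. Hence, if $A$ is the adjacency matrix of a graph of clique-width at most $k$, then $\rw(A)\le k$ over every field.
\end{remark}

We need a standard way of cutting a tree into pieces. Suppose that some nodes of a decomposition are marked. The \emph{successors} of a node are its maximal marked proper descendants, and its \emph{own vertices} are its vertices that lie in no successor.

\begin{lemma}
\label{lem:mark}
Given a decomposition on $U$ and an integer $L\ge1$, we can mark in linear time at most $2|U|/L+1$ nodes, including the root, so that each marked node has at most two successors and at most $2L$ own vertices.
\end{lemma}
\begin{proof}
Working bottom-up, mark a node if it has at least $L$ own vertices, if the subtrees of both its children contain marked nodes, or if it is the root. An unmarked node has at most one successor and fewer than $L$ own vertices, which gives the bounds for marked nodes. At most $|U|/L$ nodes satisfy the first condition. Those that satisfy the second are the branching nodes of the tree of marked nodes, so there are at most $|U|/L$ of them as well.
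\end{proof}

We call a symmetric matrix $H$ \emph{linked} if, for all disjoint sets $P,Q$ and every vertex $v\notin P\cup Q$,
\begin{equation}
\label{eq:linked}
\rk H[P,Q]=\min\{\rk H[P+v,Q],\ \rk H[P,Q+v]\}.
\end{equation}
Principal submatrices of a linked matrix are linked. By placing the remaining vertices one at a time, we see that any disjoint $P$ and $Q$ are separated by a cut of rank exactly $\rk H[P,Q]$.

For a vector $z$ indexed by $U$, let $M_z=M+\operatorname{diag}(z)$. The next lemma combines the nullity theorem~\cite{FM} with a familiar argument on matrices with indeterminate entries (see~\cite{Mur}).

\begin{lemma}
\label{lem:inverse}
Let $M$ be a symmetric matrix on $U$.
\begin{itemize}
\item[(a)] If $M$ is nonsingular, then $\rho_{M^{-1}}=\rho_M$.
\item[(b)] If $U=R\cup S$ is a partition and $M[R]$ is nonsingular, then the Schur complement $M[S]-M[S,R]M[R]^{-1}M[R,S]$ has rank-width at most $\rw(M)$.
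\item[(c)] If the entries of $z$ are independent indeterminates, then $M_z^{-1}$ is linked.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M$ be nonsingular and let $P,Q$ be disjoint. The map $x\mapsto M^{-1}x$ identifies the kernel of $M^{-1}[P,Q]$ with the kernel of $M[U\sm Q,U\sm P]$, where vectors are padded with zeros. Therefore
\begin{equation}
\label{eq:nullity}
\rk M^{-1}[P,Q]=\rk M[U\sm Q,U\sm P]-|U\sm(P\cup Q)|.
\end{equation}
Taking $Q=U\sm P$ gives (a). For (b), add indeterminates to the diagonal of $M[S]$. This changes only the diagonal of the Schur complement and makes $M$ nonsingular. The Schur complement is now the inverse of $M^{-1}[S]$, and we apply (a) twice.

For (c), let $Y=M_z[U\sm Q,U\sm P]$, in which $z_v$ occurs only in position $vv$. Let $r$ be the rank of $Y$ without row $v$ and column $v$. Let $r+a$ be its rank without column $v$, and $r+b$ its rank without row $v$, so that $a,b\in\{0,1\}$. If $a=b=1$, then $\rk Y=r+2$. Otherwise, elementary operations clear row $v$ or column $v$ except in position $vv$. That entry stays nonzero because it involves $z_v$, so $\rk Y=r+1$. In all cases $\rk Y=1+\min\{r+a,r+b\}$, and \eqref{eq:nullity} turns this into \eqref{eq:linked}.
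\end{proof}

\section{Diagonalizing Along a Decomposition}
\label{sec:diag}

Let $B$ be a symmetric matrix on a set $V$ of $n$ vertices, and let $1\le w\le n$. A \emph{$w$-skeleton} of $B$ is a decomposition, marked as in Lemma~\ref{lem:mark} with $L=w$, together with the following data for each marked node $X$.
\begin{itemize}
\item A set $K_X\subseteq\Phi_X$ of at most $w$ vertices, where $\Phi_X$ consists of the own vertices of $X$ and the sets $K_Y$ of its successors $Y$. At the root, $K_V=\emptyset$.
\item A matrix $\Gamma_X$ such that $B[\Phi_X,V\sm X]=\Gamma_X\,B[K_X,V\sm X]$.
\item The off-diagonal entries of $B[\Phi_X]$.
\end{itemize}
Note that $|\Phi_X|\le4w$ and that none of this depends on the diagonal of $B$. Similar representations are common in fast direct solvers~\cite{MO}.

The next proof is the elimination scheme of~\cite{FHJT}, with its rows of type-i and type-ii. We carry it out on blocks of vertices, as is done for tree-width in~\cite{Sol}. We use two results on dense real matrices with at most $s$ rows and columns. In $O(s^\omega)$ operations one can find a nonsingular $P$ such that $PY$ has only $\rk Y$ nonzero rows~\cite{IMH}. If $Y$ is symmetric, one can find a nonsingular $P$ such that $P^TYP$ is diagonal within the same bound~\cite{DP,Sol}. (The factorizations in these two papers may leave diagonal blocks of order two, which are diagonalized directly.)

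\begin{lemma}
\label{lem:diag}
Given a $w$-skeleton and the diagonal of a real symmetric matrix $B$, we can compute a diagonal matrix congruent to $B$ in $O(w^{\omega-1}n)$ operations.
\end{lemma}
\begin{proof}
Products and orthogonality refer to the form $f^TBg$, and $e_v$ is the unit vector of $v$. Call a vector supported on $X$ \emph{closed} if it is orthogonal to $e_v$ for all $v\notin X$. We process the marked nodes bottom-up. After processing $X$, there is a basis of $\R^X$ that consists of
\begin{itemize}
\item \emph{finished} vectors, which are closed and orthogonal to all other basis vectors;
\item at most $w$ further closed vectors, said to have \emph{type-i};
\item one \emph{type-ii} vector $f_u$ for each $u\in K_X$, such that $f_u-e_u$ is closed.
\end{itemize}
The basis itself is never computed. We output $f^TBf$ when $f$ becomes finished, and we store the Gram matrix of the unfinished vectors.

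To process $X$, start with the bases of its successors and the vectors $f_u=e_u$ of its own vertices. At most $6w$ of these vectors are unfinished, and their Gram matrix is known. Indeed, consider two distinct vectors that do not come from a common successor. Their product is $0$ if one of them has type-i, and it is $B[u,v]$ if they are $f_u$ and $f_v$.

We make three changes of basis. First, for $u\in\Phi_X\sm K_X$, replace $f_u$ by $f_u-\sum_{v\in K_X}\Gamma_X[u,v]f_v$. This vector is closed, and we give it type-i. Second, diagonalize the Gram matrix of the type-i vectors. Use those with nonzero diagonal entry to clear their products with the type-ii vectors, and declare them finished. This only adds closed vectors to the type-ii vectors. Third, the Gram matrix of the remaining type-i vectors is zero, and their products with the type-ii vectors form a matrix with at most $w$ columns. Reduce it so that it has at most $|K_X|$ nonzero rows, and declare the vectors of the zero rows finished.

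This restores the invariant in $O(w^\omega)$ operations, and there are at most $3n/w$ marked nodes. Since $K_V=\emptyset$, all vectors are finished at the root.
\end{proof}

\begin{theorem}
\label{thr:given}
Let $G$ be a graph of order $n$ with adjacency matrix $A$, given by a slick $k$-expression of length $\ell$, where $k\le n$. After preprocessing in time $O(\ell+kn)$, a diagonal matrix congruent to $A+\Delta$ can be computed deterministically in $O(k^{\omega-1}n)$ operations for any real diagonal matrix $\Delta$.
\end{theorem}
\begin{proof}
We turn the parse tree into a $k$-skeleton. For a marked node $X\ne V$, let $K_X$ contain one vertex for each label that occurs on $\Phi_X$ at $X$. By Remark~\ref{rem:cw}, $\Gamma_X$ may map each vertex to the representative of its label. There are $O(k)$ nodes between $X$ and its successors, so we can follow the labels of the vertices of $\Phi_X$ through them in time $O(k^2)$. Each new entry of $A[\Phi_X]$ is read from the relation at the least common ancestor of the two vertices. The total time is $O(\ell+kn)$, and Lemma~\ref{lem:diag} applies.
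\end{proof}

Every graph has a slick $n$-expression of length $O(n^2)$. Thus a bound $O(k^{\alpha-1}n)$ in Theorem~\ref{thr:given}, with $\alpha\ge2$, would diagonalize all adjacency matrices in time $O(n^\alpha)$.

\section{Balanced Cuts}
\label{sec:cuts}

From now on $n$ is the order of the input matrix, all matrices to be decomposed have order at most $n$, and $1\le k\le2n$. The symbol $\poly$, with no argument, stands for a quantity bounded by a fixed polynomial in $k$ and $\log n$. An event holds \emph{with high probability} if it fails with probability at most $n^{-a}$, where the constant $a$ can be made as large as we wish by adjusting the other constants. Random field elements are drawn uniformly from a set $\Sigma\subseteq\F$ whose size is a sufficiently large power of $n$. We use the Schwartz--Zippel lemma: a nonzero polynomial of degree $j$ vanishes at such a random point with probability at most $j/|\Sigma|$. With no attempt at optimization, we set
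\[
s=256k^2,\quad \varepsilon=2^{-21},\quad \delta=2^{-7}\varepsilon^2,\quad \gamma=\delta/32,\quad w_0=3s/\gamma,\quad w=w_0+s.
\]

Random signs on $s$ vertices have an imbalance of order $\sqrt s$ on each side of a balanced cut, and this outweighs a cut-rank of $k$. Svitkina and Fleischer~\cite{SF} use this effect to find sparse cuts of submodular functions, and it also underlies the Imry--Ma argument in statistical physics~\cite{IM}. We need a version that gives constant balance. A row or column of a matrix is \emph{redundant} if deleting it does not change the rank.

\begin{lemma}
\label{lem:signs}
Let $H$ be a linked matrix on a set $W$ of $s$ vertices, with $\rw(H)\le k$. Put each vertex into $P$ or $Q$ by a fair coin. With probability at least $2^{-7}$, the matrix $H[P,Q]$ has more than $\varepsilon s$ redundant rows and more than $\varepsilon s$ redundant columns.
\end{lemma}
\begin{proof}
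Let $x_v=1$ on $P$ and $x_v=-1$ on $Q$. Write $x(Z)=\sum_{v\in Z}x_v$, and put
\[
\varphi(Z)=x(Z)-\rho(Z),\qquad \varphi^*=\max_{Z\subseteq W}\varphi(Z),\qquad \psi(x)=\max_{|Z|\le\varepsilon s}\bigl(x(Z)-\rho(Z)\bigr).
\]
Since $x(P)-x(Z)=|P\sd Z|$, the set $P$ maximizes $\varphi$. If row $u$ is not redundant, then $\rk H[P-u,Q]=\rho(P)-1$, and \eqref{eq:linked} forces $\rho(P-u)=\rho(P)-1$. So $P-u$ is a maximizer too. Likewise, $P+v$ is a maximizer if column $v$ is not redundant. By submodularity, maximizers are closed under intersection and union. Hence $P_0$ and $W\sm Q_0$ are maximizers, where $P_0$ and $Q_0$ are the sets of redundant rows and columns. If $|P_0|\le\varepsilon s$, then $\varphi^*\le\psi(x)$. If $|Q_0|\le\varepsilon s$, then $\varphi^*\le x(W)+\psi(-x)$. It therefore suffices to show that, with probability at least $2^{-7}$,
\begin{equation}
\label{eq:goal}
\varphi^*>\psi(x)\qquad\text{and}\qquad\varphi^*>x(W)+\psi(-x).
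\end{equation}

An optimal decomposition has a node $Y$ with $s/3\le|Y|\le2s/3$ and $\rho(Y)\le k$. Let $x'$ be obtained from $x$ by reversing the signs on $Y$. Then $x(Z\sd Y)=x(Y)+x'(Z)$ for every $Z$, so \eqref{eq:triangle} gives
\begin{equation}
\label{eq:flip}
\varphi^*\ge x(Y)+\psi(x')-k.
\end{equation}

The Efron--Stein inequality~\cite[Theorem~3.1]{BLM} states that $\Var\psi\le\sum_v\mathbb{E}(\psi(x)-\psi(x^{v}))_+^2$, where $x^v$ is $x$ with the sign of $v$ drawn afresh. Given $x$, fix a set $Z$ that attains $\psi(x)$. Redrawing $x_v$ can lower $\psi$ only if $v\in Z$ and the sign changes, and then by at most $2$. Thus $\Var\psi\le2\varepsilon s=512\,\varepsilon k^2$. Each of $x$, $-x$ and $x'$ is uniformly distributed. By Chebyshev's inequality, $\psi(x)$, $\psi(-x)$ and $\psi(x')$ are all within $k$ of their common mean, except with probability $1536\,\varepsilon<2^{-10}$.

A sum of $j$ random signs has second moment $j$ and fourth moment at most $3j^2$. By the Paley--Zygmund inequality and symmetry, it is at least $\sqrt j/2$ with probability at least $3/32$. As $\sqrt{s/3}/2>4k$, we have both $x(Y)\ge4k$ and $x(W\sm Y)\le-4k$ with probability at least $9\cdot2^{-10}$.

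So, with probability at least $2^{-7}$, the three values of $\psi$ differ by at most $2k$ and $x(Y)\ge4k+\max\{0,x(W)\}$. Then \eqref{eq:flip} implies \eqref{eq:goal}.
\end{proof}

Now let $H$ be linked on a set $X$, and let $W\subseteq X$ be a set that we wish to split evenly. For disjoint $P,Q\subseteq X$, let $P^*$ and $Q^*$ be the lexicographically first row basis and column basis of $H[P,Q]$. Then $H[P^*,Q^*]$ is nonsingular, and we define
\begin{equation}
\label{eq:E}
E=H-H[X,Q^*]\,H[P^*,Q^*]^{-1}H[P^*,X].
\end{equation}
The rows $P^*$ and the columns $Q^*$ of $E$ vanish, and
\begin{equation}
\label{eq:rankE}
\rk H[P',Q']=|P^*|+\rk E[P',Q']\qquad\text{for } P'\supseteq P^*,\ Q'\supseteq Q^*.
\end{equation}
Let $c(u)=\{u\}\cup\{v:E[u,v]\ne0\}$ and $c(I)=\bigcup_{u\in I}c(u)$. The procedure \texttt{Cut} is given in Figure~\ref{fig:cut}.

\begin{figure}[h]
\begin{tabbing}
aaa\=aaa\=aaa\= \kill
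\> \texttt{Cut}$(H,W)$\\
\> choose $s-2$ distinct random vertices of $W$; split them into $P,Q$ by fair coins;\\
\> let $W'=W\sm(P\cup Q)$ and $\theta(u)=|W'\sm c(u)|/|W'|$;\\
\> estimate $\theta(u)$ for all $u\in W'$ from $O(\log n)$ random vertices of $W'$;\\
\> list the vertices $u\in W'$ whose estimate is at least $3\delta/16$;\\
\> find the shortest prefix $I$ of the list with $|c(I)\cap W'|\ge\delta|W'|/16$;\\
\> {\bf if} $I$ exists {\bf then return} $Z=P^*\cup c(I)$
\end{tabbing}
\caption{Procedure \texttt{Cut}.}
\label{fig:cut}
\end{figure}

\begin{lemma}
\label{lem:cut}
Let $H$ be linked on $X$ with $\rw(H)\le k$, and let $W\subseteq X$ have at least $w_0$ vertices. Any set $Z$ returned by \texttt{Cut} satisfies
\begin{equation}
\label{eq:factor}
H[Z,X\sm Z]=H[Z,Q^*]\,H[P^*,Q^*]^{-1}H[P^*,X\sm Z],
\end{equation}
so this block has rank at most $s$. With probability at least $\delta/16$, a set is returned and $\gamma|W|\le|Z\cap W|\le(1-\gamma)|W|$.
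\end{lemma}
\begin{proof}
We must show that $E[a,b]=0$ for $a\in Z$ and $b\notin Z$. We may assume that $a\notin P^*$ and $b\notin Q^*$. Choose $u\in I$ with $a\in c(u)$. As $b\notin c(u)$, we have $E[u,b]=0$, which settles the case $a=u$. Otherwise $u,a,b$ are distinct vertices outside $P^*\cup Q^*$, and $E[u,a]\ne0$. Apply \eqref{eq:linked} to $P^*+u$, $Q^*+b$ and the vertex $a$. By \eqref{eq:rankE}, adding $a$ to the columns raises the rank. So adding it to the rows does not, and $E[a,b]=0$.

Let $u,v$ be distinct random vertices of $W'$. The tuple $(P,Q,u,v)$ can also be generated by choosing $s$ random vertices of $W$, splitting them by fair coins, and then removing a random ordered pair $(u,v)$ of them. By Lemma~\ref{lem:signs}, with probability at least $2^{-7}\varepsilon^2=\delta$ the vertex $u$ was a redundant row and $v$ was a redundant column. Deleting a redundant row does not change the dependencies among columns. So in this event $\rk H[P+u,Q+v]=\rk H[P,Q]$, and hence $E[u,v]=0$.

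It follows that $\mathbb{E}\,\theta(u)\ge\delta/2$, so $\theta(u)\ge\delta/4$ with probability at least $\delta/4$. Therefore, with probability at least $\delta/8$ over $P$ and $Q$, at least $\delta|W'|/8$ vertices of $W'$ have $\theta(u)\ge\delta/4$. By Hoeffding's inequality, with probability at least $1/2$ all estimates are within $\delta/16$ of the truth. Suppose that both events occur. Then the list has at least $\delta|W'|/8$ vertices, so $I$ exists. Every listed vertex has $|c(u)\cap W'|\le(1-\delta/8)|W'|$. The minimality of $I$ now gives
\[
\delta|W'|/16\le|Z\cap W'|\le(1-\delta/16)|W'|,
\]
and the claim follows from $|W'|\ge|W|/2$.
\end{proof}

A \emph{hierarchical form} of a symmetric matrix $H$ is a decomposition of width at most $w$ and depth at most $h$, together with a factorization of $H[X,X']$ of inner dimension at most $w$ for each pair of siblings $X,X'$. Here $h$ is a sufficiently large constant multiple of $\log n$, fixed by the next proof.

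\begin{remark}
\label{rem:product}
A hierarchical form yields any product $H[I,K]y$ in time $\poly\cdot(|I|+|K|)$. Each vertex of $K$ adds its contribution to a vector of length at most $w$ at each of its ancestors. Each vertex of $I$ then reads these vectors at the siblings of its ancestors. For this purpose we store the diagonal of $H$ with the form.
\end{remark}

The next construction follows the usual top-down scheme for width parameters, as in~\cite{OS}. Its implementation uses the peeling technique of Lin, Lu and Ying~\cite{LLY}, who assume that the tree is known.

\begin{lemma}
\label{lem:decompose}
Let $M$ be symmetric on $U$ with $\rw(M)\le k$, and let $z\in\Sigma^U$ be uniformly random. There is a procedure \texttt{Decompose} such that, with high probability, $M_z$ is nonsingular and the procedure finds a hierarchical form of $H=M_z^{-1}$. It uses $\poly$ products of $H$ with vectors and $\poly\cdot|U|$ other operations.
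\end{lemma}
\begin{proof}
First let $z$ consist of indeterminates. By Lemma~\ref{lem:inverse}, $H$ is linked and $\rho_H=\rho_M$. Starting at $U$, we split each node $X$ with $|X|>1$ as follows. If $|X|<w_0$, split it into halves in a fixed way. Otherwise let $W=X$ if $\rho(X)<w_0$, and let $W$ be the lexicographically first row basis of $H[X,U\sm X]$ if $\rho(X)\ge w_0$. Run \texttt{Cut}$(H[X],W)$ up to $O(\log n)$ times, until it returns a set $Z$ that is balanced as in Lemma~\ref{lem:cut}. This succeeds with high probability. The children of $X$ are $Z$ and $X\sm Z$.

We claim that all nodes have cut-rank less than $w$. This is clear for the root and for nodes with fewer than $w_0$ vertices. If $\rho(X)<w_0$, then the children produced by \texttt{Cut} have cut-rank at most $\rho(X)+s<w$. Suppose that $w_0\le\rho(X)<w$. As $H$ is linked, there is $Z'\subseteq U$ with $Z'\cap X=Z$ and $\rho(Z')\le s$. The rows of $H[W\sm Z,U\sm X]$ are independent, and its columns in $Z'$ have rank at most $s$. Hence $\rho(Z'\cup X)\ge|W\sm Z|-s$, and submodularity gives
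\[
\rho(Z)\le\rho(X)+\rho(Z')-\rho(Z'\cup X)\le\rho(X)+2s-\gamma w_0=\rho(X)-s<w_0 .
\]
The same holds for $X\sm Z$, which proves the claim. It also shows that, of any two consecutive splits by \texttt{Cut} along a path, one has $W=X$. Such a split shrinks the node by a factor $1-\gamma$, so the depth is $O(\log n)$.

Next we substitute random values for $z$. Fix the random choices made by \texttt{Cut}. By \eqref{eq:rankE}, the run just described is determined by the ranks of $n^{O(1)}$ submatrices of $H$. Each of these ranks is witnessed by a minor of the adjugate of $M_z$, which is a nonzero polynomial of degree at most $n^2$. With high probability neither these minors nor $\det M_z$ vanish at the chosen point. Then the run is unchanged and the identities \eqref{eq:factor} remain valid. The width is unchanged by Lemma~\ref{lem:inverse}(a).

It remains to bound the cost. We build the tree level by level. At any stage the current leaves partition $U$, and the factorizations already found describe all entries of $H$ between different parts. Subtracting their contribution, we can multiply every diagonal block $H[X]$ by a vector of our choice, simultaneously, with one product by $H$ and $\poly\cdot|U|$ operations. So it suffices to split $X$ using $\poly$ products by $H[X]$ and $\poly\cdot|X|$ operations.

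If $|X|<w_0$, we read all of $H[X]$. Otherwise, $H[X,U\sm X]$ consists of rows of at most $h$ blocks of the form \eqref{eq:factor} or their transposes. Each block is spanned by at most $s$ known columns, so we obtain $\rho(X)$ and $W$ by elimination. In \texttt{Cut}, we read the columns of $H[X]$ indexed by $P$, $Q$ and the sampled vertices. This gives the estimates and allows us to multiply by $E$. For any prefix $I$, the set $c(I)$ is, with high probability, the union of $I$ and the support of a random combination of the rows $I$ of $E$. So binary search finds the shortest prefix with $O(\log n)$ products.
\end{proof}

\section{The Algorithm}
\label{sec:algorithm}

To use Lemma~\ref{lem:decompose} we must multiply by $M_z^{-1}$ before a decomposition of $M$ is known. The recursive procedure \texttt{Invert} in Figure~\ref{fig:invert} achieves this. In the rest of the section we describe its steps, fix its parameters $p$, $q$ and $\sigma$, and prove that it works.

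\begin{figure}[h]
\begin{tabbing}
aaa\=aaa\=aaa\= \kill
\> \texttt{Invert}$(M,z)$\\
\> {\bf input}: an oracle for a symmetric matrix $M$ on $U$, a random vector $z\in\Sigma^U$\\
\> {\bf output}: a hierarchical form of $M_z^{-1}$\\
\> {\bf if} $|U|\le\sigma$ {\bf then} read $M$ and compute $M_z^{-1}$ directly\\
\> {\bf else}\\
\>\> sample $R_0\subseteq U$ at rate $p$, and $J\subseteq R_0$ at rate $q/p$;\\
\>\> let $T$ be the tree returned by \texttt{Invert}$(M[R_0],z')$, for a fresh random $z'$;\\
\>\> $(R,S,\Gamma,N)=$ \texttt{Halve}$(M,R_0,J,T)$ (Lemma~\ref{lem:halve});\\
\>\> $H_R=$ \texttt{Invert}$(M[R],z|_R)$;\\
\>\> set up an oracle for $M'=M[S]-M[S,R]H_RM[R,S]$ (Lemma~\ref{lem:schur});\\
\>\> $H_S=$ \texttt{Invert}$(M',z|_S)$;\\
\> {\bf return} \texttt{Decompose}$(M_z^{-1})$ (Lemmas~\ref{lem:decompose} and~\ref{lem:schur})
\end{tabbing}
\caption{High level description of \texttt{Invert}.}
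\label{fig:invert}
\end{figure}

Schur complements may be dense, so we never write them down. An \emph{oracle} for $M$ with vertex weights $\mu\ge0$ returns any product $M[I,K]y$ in time $\poly\cdot(|I|+|K|)+O(\mu(K))$, where $\mu(K)$ is the total weight of $K$. An oracle for $M$ also serves its principal submatrices. The input matrix has an oracle in which $\mu(v)$ is the number of nonzero entries in column $v$.

We use a standard hashing device, which we call a \emph{sketch of order $j$}.

\begin{lemma}
\label{lem:sketch}
For $j\le\poly$ there is a random matrix $\Omega$ with rows indexed by $U$, with $\poly$ columns and with $O(\log^2n)$ nonzero entries per row, such that:
\begin{itemize}
\item[(a)] for any fixed matrix $Y$, with high probability $\rk Y\Omega\ge\min\{\rk Y,j\}$;
\item[(b)] any fixed row vector $y$ with at most $j$ nonzero entries is recovered from $y\Omega$ in time $\poly$, with high probability.
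\end{itemize}
With an oracle, the product of $M[I,K]$ and the rows $K$ of $\Omega$ takes time $\poly\cdot(|I|+|K|)+\Ot(\mu(K))$.
\end{lemma}
\begin{proof}
In each of $O(\log n)$ independent rounds, throw the vertices into $4j^2$ buckets at random. For each bucket, $\Omega$ has a column with random entries on the bucket and zeros elsewhere. It also has the indicator vector of the bucket and, for each binary digit, the indicator vector of the vertices in the bucket whose index has that digit equal to one. In each round, any fixed set of at most $j$ vertices lands in distinct buckets with probability at least $7/8$.

For (a), fix $\min\{\rk Y,j\}$ independent columns of $Y$. With high probability some round separates them. The corresponding minor of $Y\Omega$ is then a nonzero polynomial in the random entries. For (b), each round that separates the support of $y$ displays its values and their positions, and we take the majority answer. For the last statement, call the oracle once on the support of each column of $\Omega$.
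\end{proof}

\begin{lemma}
\label{lem:test}
Given an oracle for any symmetric $M$ and a decomposition of depth at most $h$, we can decide with high probability whether its width is at most $w$. If it is, we obtain for each node $X$ a matrix $Y_X$ with $\poly$ columns whose rows have the same linear dependencies as those of $M[X,U\sm X]$. The time is $\poly\cdot|U|+\Ot(\mu(U))$.
\end{lemma}
\begin{proof}
Let $Y_X$ be the product of $M[X,U\sm X]$ and the corresponding rows of a sketch of order $w+1$. If $X'$ is the sibling of $X$, then $Y_X$ is the sketch of $M[X,X']$ plus the rows $X$ of the matrix of their parent. So all $Y_X$ can be computed top-down in the stated time. By Lemma~\ref{lem:sketch}(a), with high probability $\min\{\rho(X),w+1\}\le\rk Y_X\le\rho(X)$ for all nodes $X$.
\end{proof}

We now come to the procedure \texttt{Halve}. For a sufficiently large constant $C_0$, put
\begin{gather*}
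d=wh+1,\qquad p=\frac1{20d},\qquad t=\Bigl\lceil\frac{C_0k\log n}{p}\Bigr\rceil,\\
L=30(3kh+1)t,\qquad q=\frac1{40L},\qquad \sigma=\Bigl\lceil\frac{C_0d\log n}{q}\Bigr\rceil.
\end{gather*}
All of $d,t,L,\sigma$ are at most $\poly$. Note that $J$ contains each vertex of $U$ independently with probability $q$.

\begin{lemma}
\label{lem:halve}
Let $M$ be given by an oracle, with $\rw(M)\le k$ and $|U|>\sigma$. Let $J\subseteq R_0$ be sampled as in Figure~\ref{fig:invert}, and let $T$ be any decomposition of $M[R_0]$ of width at most $w$ and depth at most $h$. With high probability, in time $\poly\cdot|U|+\Ot(\mu(U))$ we find a partition $U=R\cup S$ with $|S|=\lfloor|U|/2\rfloor$, and matrices $\Gamma$ and $N$ with at most $\sigma$ nonzero entries per column, such that
\begin{equation}
\label{eq:halve}
M[U,S]=M[U,R]\,\Gamma+N .
\end{equation}
\end{lemma}
\begin{proof}
Call $v\in U$ \emph{quiet} on a node $X$ of $T$ if $M[v,J\cap X]$ lies in the row space of $M[R_0\sm X,J\cap X]$. This space has dimension at most $w$. Send every $v\in U$ down $T$ from the root. At a node with children $X,X'$, it moves to $X$ if it is quiet on $X'$, and otherwise to $X'$ if it is quiet on $X$. If it is quiet on neither, it is \emph{lost}. The vertices that reach a common leaf form a \emph{group}.

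The members of a group are quiet on the same nodes, at most $h$ of them, which cover all of $R_0$ except one vertex. So their rows, restricted to $J$, have rank at most $d$. Choose a basis of these restricted rows in each group. We will show that at least half of the vertices are neither lost nor in a basis, and we take $S$ among them. Column $v$ of $\Gamma$ expresses $M[v,J]$ in the basis of its group, and $N$ is defined by \eqref{eq:halve}.

\emph{The samples.} For the analysis, mark an optimal decomposition of $M$ by Lemma~\ref{lem:mark} with parameter $L$. Call the sets of own vertices of the marked nodes \emph{clusters}. They partition $U$ into at most $3|U|/L$ sets of size at most $2L$, and each has cut-rank at most $3k$ by \eqref{eq:triangle}. For $v$ in a cluster $C$, put $y_v=M[v,U\sm C]$. A \emph{flat} of $C$ is a subspace spanned by some of these vectors. With high probability the following hold.
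\begin{itemize}
\item[(i)] $1\le|R_0|\le2p|U|$ and $|J|\le2q|U|$.
\item[(ii)] If two flats of a cluster $C$ together contain $y_r$ for all $r\in C\cap R_0$, then they contain $y_v$ for all but at most $t$ vertices $v\in C$.
\item[(iii)] Every combination of at most $d+1$ rows of $M$ that vanishes on $J$ has at most $\sigma$ nonzero entries.
\end{itemize}
Part (i) is Chernoff's bound. The other two parts are $\varepsilon$-net arguments~\cite{HW}. A sample at rate $p$ misses a fixed set of more than $t$ vertices with probability at most $e^{-pt}$, and there are at most $n(n+1)^{6k}$ choices of a nonempty cluster and two flats. This gives (ii). For (iii), there are at most $(n+1)^{2d+2}$ choices of a set $I$ of at most $d+1$ rows and a subspace spanned by columns of $M[I,U]$. If more than $\sigma$ columns lie outside the subspace, then $J$ misses them with probability at most $e^{-q\sigma}$. Hence, for every $I$, all but $\sigma$ columns of $M[I,U]$ lie in the span of the columns of $M[I,J]$, and (iii) follows. These events do not involve $T$, and (iii) bounds the number of nonzero entries in each column of $N$.

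\emph{Few vertices are lost.} Let $C$ be a cluster disjoint from $J$. Let $F$ be the span of the $y_r$ with $r\in C\cap R_0$. For a node $X$ of $T$, let $F_X$ be the span of the $y_r$ with $r\in(C\cap R_0)\sm X$. Since $J\subseteq U\sm C$, a vertex $v\in C$ with $y_v\in F_X$ is quiet on $X$.

By (ii), at most $t$ vertices of $C$ have $y_v\notin F$. Suppose that $y_v\in F$ and that $v$ is lost at the siblings $X,X'$. Then $y_v\notin F_X\cup F_{X'}$, and in particular $F_X\ne F$. As $X$ and $X'$ are disjoint, $F_X\cup F_{X'}$ contains $y_r$ for all $r\in C\cap R_0$. So, by (ii), at most $t$ vertices of $C$ are lost at this pair. Now fix at most $3k$ vertices of $C\cap R_0$ whose vectors span $F$. A node with $F_X\ne F$ must contain one of them, so there are at most $3kh$ such nodes below the root. Thus $C$ has at most $(3kh+1)t=L/30$ lost vertices.

Altogether, the clusters disjoint from $J$ have at most $|U|/10$ lost vertices. The other clusters have at most $2L|J|\le|U|/10$ vertices, and the bases have at most $d|R_0|\le|U|/10$. This leaves more than half of the vertices available for $S$.

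\emph{Running time.} Apply Lemma~\ref{lem:test} to $M[R_0]$ and $T$. By symmetry, the kernel of $M[R_0\sm X,J\cap X]$ is the space of dependencies among the rows $J\cap X$ of $Y_X$. Draw a vector $g_X$ from it in time $\poly\cdot|X|$, by choosing the free coordinates at random. With high probability, $v$ is quiet on $X$ exactly when $M[v,J\cap X]g_X=0$. One oracle call tests all vertices that have reached the parent of $X$, so each level of $T$ costs $\poly\cdot|U|+O(\mu(U))$. A sketch of $M[U,J]$ of order $d$ preserves the dependencies within each group, and gives the bases and $\Gamma$. Finally, take a fresh sketch $\Omega$ of order $\sigma$. From $M\Omega$ we compute $N^T\Omega=M[S,U]\Omega-\Gamma^TM[R,U]\Omega$, and we recover $N$ by Lemma~\ref{lem:sketch}(b).
\end{proof}

The point of \eqref{eq:halve} is that we can now handle the Schur complement without using $M$ again.

\begin{lemma}
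\label{lem:schur}
Suppose that we have \eqref{eq:halve} and a hierarchical form of $H_R=M_z[R]^{-1}$. Then $M'=M[S]-M[S,R]H_RM[R,S]$ has rank-width at most $k$. It has an oracle with zero weights that makes no calls to the oracle for $M$. Given also a hierarchical form of the inverse $H_S$ of $M'+\operatorname{diag}(z|_S)$, we can multiply $M_z^{-1}$ by a vector in time $\poly\cdot|U|$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:inverse}(b). Let $N_0=N[R,S]-\operatorname{diag}(z|_R)\Gamma$, which has at most $2\sigma$ nonzero entries per column. By \eqref{eq:halve}, $M[R,S]=M_z[R]\Gamma+N_0$ and $M[S]=M[S,R]\Gamma+N[S,S]$. Hence the matrix $\Lambda=H_RM[R,S]$ equals $\Gamma+H_RN_0$, and
\begin{equation}
\label{eq:schur}
M'=N[S,S]-\Lambda^TN_0=N[S,S]-\Gamma^TN_0-N_0^TH_RN_0 .
\end{equation}
To compute $M'[I,K]y$ we need only the columns $I\cup K$ of the three sparse matrices, and one product by a submatrix of $H_R$ with at most $2\sigma|I|$ rows and $2\sigma|K|$ columns. By Remark~\ref{rem:product}, this takes time $\poly\cdot(|I|+|K|)$. The last claim follows from the same remark and the block inversion formula
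\[
M_z^{-1}=\begin{pmatrix}H_R+\Lambda H_S\Lambda^T&-\Lambda H_S\\-H_S\Lambda^T&H_S\end{pmatrix}.\qedhere
\]
\end{proof}

\begin{theorem}
\label{thr:main}
Let $B$ be a symmetric matrix of order $n$, given by the list of its $m$ nonzero entries, over a field whose size is at least a suitable fixed power of $n$. Suppose that $\rw(B)\le k$, where $k\ge1$ need not be known. There is a randomized algorithm that, with high probability, runs in time
\[
\Ot\bigl(m+\poly(k)\,n\bigr)
\]
and finds a decomposition of $B$ of width $O(k^2)$ and an $O(k^2)$-skeleton. If $B$ is real, then a diagonal matrix congruent to $B+\Delta$ can be computed from this skeleton in $O(k^{2\omega-2}n)$ operations for any real diagonal matrix $\Delta$.
\end{theorem}
\begin{proof}
First assume that $k\le2n$ is known, and run \texttt{Invert}$(B,z)$ with random $z$. We follow the run until one of the high probability events above fails, if this ever happens.

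Every call receives a matrix of rank-width at most $k$, by Lemma~\ref{lem:schur}. Moreover, given its matrix, its vector $z$ is uniformly random. Indeed, $R$ and $S$ are chosen without looking at $z$, and $M'$ depends on $z$ only through $z|_R$. The success of \texttt{Decompose} in a call is an event determined by the matrix, by $z$ and by fresh random choices. So Lemma~\ref{lem:decompose} bounds its failure probability, even though the same $z$ is also used in the recursive calls.

A call on $U$ makes three calls on at most $\lceil|U|/2\rceil$ vertices each, and on at most $(1+2p)|U|$ vertices in total. The recursion depth is thus at most $\lceil\log_2n\rceil$. Since $p=O(1/\log n)$, the calls at depth $j$ have total size at most $(1+2p)^jn=O(n)$. There are therefore $O(n\log n)$ calls, and with high probability no event fails.

Every oracle is a restriction either of the oracle for $B$ or of one given by \eqref{eq:schur}. So the polynomial in its cost does not grow with the depth of the recursion. By Lemmas~\ref{lem:decompose}, \ref{lem:halve} and~\ref{lem:schur}, a call costs $\poly\cdot|U|+\Ot(\mu(U))$ apart from its recursive calls. The expected total weight of these recursive calls is at most $(1+p)\mu(U)$. Hence the expected total weight at depth $j$ is at most $(1+p)^jm=O(m)$. By Markov's inequality, with probability at least $1/2$ the run succeeds within a time bound $\Ot(m)+\poly\cdot n$. By Lemma~\ref{lem:inverse}(a), the tree that it returns is a decomposition of $B$ of width at most $w$.

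If $k$ is not known, try $k'=1,2,4,\dots$ in its place. For each $k'$ make $O(\log n)$ independent runs, and abandon a run if it exceeds its time bound or cannot continue. Test each returned tree of depth at most $h$ by Lemma~\ref{lem:test}, which makes no assumption on the rank-width. Stop at the first tree that passes. With high probability all tests are correct and we stop with $k'<2k$. This costs a factor $O(\log^2n)$.

Finally, mark the tree by Lemma~\ref{lem:mark} with parameter $\min\{w,n\}$. Working bottom-up, let $K_X$ be a basis of the rows $\Phi_X$ of $Y_X$, and let $\Gamma_X$ express these rows in that basis. Look up the entries of $B[\Phi_X]$ in the sorted input. This yields a $\min\{w,n\}$-skeleton within the time bound, and the last statement follows from Lemma~\ref{lem:diag}.
\end{proof}

\begin{corollary}
\label{cor:count}
Let $G$ be a graph with $n$ vertices, $m$ edges and clique-width $k$, given by adjacency lists. After randomized preprocessing, which with high probability succeeds in time $\Ot(m+\poly(k)\,n)$, the number of eigenvalues of $G$ in any real interval can be computed in time $O(k^{2\omega-2}n)$.
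\end{corollary}
\begin{proof}
By Remark~\ref{rem:cw}, Theorem~\ref{thr:main} applies to $A$. Diagonalize $A-cI$ for each finite endpoint $c$ of the interval, and use Sylvester's Law of Inertia.
\end{proof}

\section{Example}
\label{sec:example}

To see why \texttt{Cut} works with an inverse, consider the path with vertices $1,\dots,n$ in their natural order, which the algorithm does not know. For simplicity take $z_v=2$ for all $v$. Then $H=(A+2I)^{-1}$ has entries
\[
H[u,v]=(-1)^{u+v}\,\frac{u\,(n+1-v)}{n+1}\qquad\text{for }u\le v .
\]
With $P=\{1\}$ and $Q=\{n\}$, equation \eqref{eq:E} gives $E[u,v]=0$ for $u\le v$, and $E[u,v]=(-1)^{u+v}(v-u)$ for $u>v$. Thus $c(u)=\{1,\dots,u\}$, and every set $c(I)$ has cut-rank at most one. The same construction applied to $A$ gives $E=A$. If $I$ consists of the multiples of $6$, then $c(I)$ has cut-rank about $n/3$ in that case.

To illustrate Lemma~\ref{lem:schur}, let $M$ be the adjacency matrix of a complete graph, and fix $r\in R$. Each column $v\in S$ equals column $r$ plus $e_r-e_v$. So \eqref{eq:halve} holds with $\Gamma=N[R,S]=e_r\mathbf{1}^T$ and $N[S,S]=-I$, where $\mathbf 1$ is the all-ones vector. Then $N_0=(1-z_r)e_r\mathbf{1}^T$, and \eqref{eq:schur} becomes
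\[
M'=-I-\bigl((1-z_r)+(1-z_r)^2H_R[r,r]\bigr)\mathbf{1}\mathbf{1}^T .
\]
This matrix is dense, but any of its submatrices can be applied to a vector in time linear in the number of rows and columns.

\section{Applications}
\label{sec:appl}

Since rank-width ignores the diagonal, other graph matrices need no extra work. Let $D$ be the diagonal matrix of degrees.

\begin{remark}
Corollary~\ref{cor:count} also holds for the Laplacian $D-A$ and the signless Laplacian $D+A$. If there are no isolated vertices, it holds for the normalized Laplacian $\mathcal L$, because $\mathcal L-cI$ is congruent to $(1-c)D-A$. For each of these matrices, bisection finds the $j$-th eigenvalue within any $\eta\in(0,1)$ in time $O(k^{2\omega-2}n\log(n/\eta))$ after the preprocessing.
\end{remark}

The authors of~\cite{FHJT} ask about matrices whose nonzero off-diagonal entries take several values. Small clique-width of the underlying graph cannot suffice, as complete graphs support arbitrary dense matrices. Theorem~\ref{thr:main} shows that small rank-width of the matrix does suffice, however many values occur. For instance, each operation of a slick $k$-expression may give its own real weight to each pair of labels, and the expression need not be known. For comparison, the quadratic time decomposition algorithm for matrices in~\cite{CKO} requires a bounded number of distinct values.

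The theorem also has a consequence outside spectral graph theory. The rank-width of a graph is the rank-width of its adjacency matrix over the field with two elements.

\begin{corollary}
\label{cor:rw}
Given a graph with $n$ vertices, $m$ edges and rank-width $k\ge1$, a rank decomposition of width $O(k^2)$ can be found with high probability in time $\Ot(m+\poly(k)\,n)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thr:main} over an extension field of degree $O(\log n)$. Cut-ranks are unchanged, and each field operation takes polylogarithmic time.
\end{proof}

Oum~\cite[Question~2]{Oum} asked whether a rank decomposition of width bounded in terms of $k$ can be found in time $2^{O(k)}n^3$. Corollary~\ref{cor:rw} gives a positive answer for randomized algorithms.

\section{Concluding Remarks}
\label{sec:conclusion}

We have shown that eigenvalues of graphs of small clique-width can be located in nearly linear time, with polynomial dependence on the width, when only the graph is given. The ideal bound would be $O(m+k^{\omega-1}n)$, which would match Theorem~\ref{thr:given}. We have not proved this. Our preprocessing loses logarithmic factors and its polynomial in $k$ has large degree. The decomposition has width $O(k^2)$ because Lemma~\ref{lem:signs} needs $\sqrt s$ to exceed $k$, and it would be interesting to know whether width $O(k)$ can be reached in polynomial time.

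It is also natural to ask for a deterministic version of Theorem~\ref{thr:main}. Finally, over the reals we have counted exact arithmetic operations, and our constants are very large. Bit complexity, numerical stability and a practical implementation remain to be studied.

\end{document}
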